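\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qun}[thm]{Question}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\spl}{\mathfrak{sl}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\hchi}{\widehat{\chi}}
\renewcommand{\phi}{\varphi}
\renewcommand{\theta}{\vartheta}
\renewcommand{\epsilon}{\varepsilon}
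\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\EL}{E}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Representation growth in higher Krull dimension]{The degree of
representation growth of semisimple groups over rings of higher Krull
dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a complete regular local ring of dimension $d\geq2$ with
finite residue field, and let $\bfG$ be a semisimple group over $\Lambda$ for
which the residue characteristic is very good. We prove that the
representation zeta function of $\bfG(\Lambda)$ has abscissa of convergence
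exactly $2^d-2$, whatever the root system and the characteristic of $\Lambda$.
For example, $\SL_n(\Z_p[\![t]\!])$ has $N^{2+o(1)}$ irreducible
representations of dimension at most $N$ whenever $p\nmid n$. The proof counts
characters of finite $p$-groups by a procedure borrowed from the decoding of
algebraic-geometric codes, and makes no use of the orbit method.

We deduce sharp exponents for the class numbers of the finite quotients of
$\bfG(\Lambda)$. We also show that, for $n\geq3$, the finitely generated
groups $\SL_n(\F_p[t_1,\dots,t_d])$ have polynomial representation growth of
degree $2^{d+O_n(\log d)}$, with a similar result for the finite
representations of universal lattices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
For a group $G$, let $r_n(G)$ count its irreducible complex representations of
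dimension $n$ up to equivalence; for profinite groups only continuous
representations are admitted. Put $R_N(G)=\sum_{n\leq N}r_n(G)$. When these
numbers are finite and unbounded, the \emph{degree of representation growth}
\[
 \alpha(G)=\limsup_{N\to\infty}\frac{\log R_N(G)}{\log N}
\]
is the abscissa of convergence of $\zeta_G(s)=\sum_n r_n(G)n^{-s}$. One speaks
of \emph{polynomial representation growth} if $\alpha(G)<\infty$.

The systematic study of this invariant began with Lubotzky and
Martin~\cite{LM}, Jaikin-Zapirain~\cite{Ja} and Larsen and Lubotzky~\cite{LL}.
For the points of a semisimple group over a ring, two problems have guided the
subject: to compute $\alpha$, and to find out which features of the group and
of the ring it reflects.

Most work concerns rings of Krull dimension $1$. One has
$\alpha(\SL_2(\Z_p))=1$ for odd $p$; see~\cite{Ja}. Avni, Klopsch, Onn and
Voll~\cite{AKOV13} combined the Kirillov orbit method with $p$-adic
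integration to obtain $\alpha(\SL_3(\Z_p))=2/3$ and $\alpha(\SL_3(\Z))=1$.
They later proved that, for arithmetic groups over number fields with the
congruence subgroup property, $\alpha$ depends on the absolute root system
alone~\cite{AKOV16}. For isotropic simple $p$-adic groups of arbitrary rank
there is the lower bound $1/15$ of~\cite{LL}. Upper bounds independent of the
rank were found by Aizenbud and Avni~\cite{AA}, and lowered to $2$ through the
work of Budur~\cite{Bu} and of Herbig, Schwarz and Seaton~\cite{HSS}. Unbounded
degrees occur among $p$-adic analytic groups with a large soluble
radical~\cite{PP}.

This paper is about rings of higher dimension, such as $\Z_p[\![t]\!]$,
$\F_q[\![t_1,t_2]\!]$ and $\Z[t]$. The local rings lead to the analytic
pro-$p$ groups whose subgroup growth was studied by Lubotzky and
Shalev~\cite{LS}. The global ones lead to the universal lattices;
cf.~\cite{KN}. These pro-$p$ groups have infinite rank and no Lie
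correspondence is available for them, so that the methods of~\cite{Ja,AKOV13}
do not apply. Nevertheless, both problems turn out to have a complete solution
for regular local rings in very good characteristic.

\subsection{Main results}
Let $\Lambda$ be a complete Noetherian local ring with maximal ideal $\mfm$ and
finite residue field $\F_q$ of characteristic $p$. Let $\bfG$ be a non-trivial
semisimple group scheme over $\Lambda$, not necessarily split. The prime $p$
is \emph{very good} for $\bfG$ if, for each irreducible component of the
absolute root system, one has $p\nmid n$ in type $A_{n-1}$, $p>2$ in types
$B,C,D$, $p>3$ in types $G_2,F_4,E_6,E_7$, and $p>5$ in type $E_8$.

\begin{thmABC}\label{thm:A}
Suppose that $\Lambda$ is regular of dimension $d\geq2$ and that $p$ is very
good for $\bfG$. Then every open subgroup $G$ of $\bfG(\Lambda)$ satisfies
\[
 \alpha(G)=2^d-2.
\]
More precisely,
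$\log R_N(G)=(2^d-2)\log N+O_G\big((\log N)^{1-1/(5d)}\big)$.
\end{thmABC}

\begin{rem}
Thus the degree determines the dimension of the ring and depends on nothing
else. It equals $2$ for $\SL_2(\Z_7[\![t]\!])$ and for
$E_8(\F_7[\![t_1,t_2]\!])$ alike. For a ring $\Lambda$ of dimension $d\geq1$
which is not regular, the proof gives $2^d-2\leq\alpha(G)\leq2^e-2$, where
$e=\dim_{\F_q}\mfm/\mfm^2$. A restriction on $p$ is necessary; see
Example~\ref{exm:bad}.
\end{rem}

Write $\mathrm{k}(H)$ for the number of conjugacy classes of a finite group
$H$, and $\pi_g$ for the fundamental group of the closed orientable surface of
genus $g\geq1$.

\begin{corABC}\label{cor:B}
Keep the hypotheses of Theorem~\ref{thm:A}, and let $H$ range over the finite
continuous quotients of $\bfG(\Lambda)$.
\begin{enumerate}
\item For every $\epsilon>0$ one has
$\mathrm{k}(H)=O_\epsilon\big(|H|^{1-2^{1-d}+\epsilon}\big)$. For
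$H=\bfG(\Lambda/\mfm^j)$ one has $\mathrm{k}(H)=|H|^{1-2^{1-d}+o(1)}$ as
$j\to\infty$.
\item The ratio $|\Hom(\pi_g,H)|/|H|^{2g-1}$ is bounded if $g>2^{d-1}$ and
unbounded if $g<2^{d-1}$.
\end{enumerate}
\end{corABC}

The last result is global. Let $\alpha_{\mathrm{fin}}(G)$ be defined like
$\alpha(G)$, but with representations of finite image only. For a commutative
ring $\mcO$, let $\EL_n(\mcO)$ be the group generated by the elementary
matrices in $\SL_n(\mcO)$.

\begin{thmABC}\label{thm:C}
Let $n\geq3$, and let $\mcO$ be a quotient of $\Z[t_1,\dots,t_{e-1}]$ of Krull
dimension $d\geq1$. Then
\[
 2^d-2\;\leq\;\alpha_{\mathrm{fin}}(\EL_n(\mcO))\;\leq\;
 (n^2+e)(2^e+n^2+2e).
\]
If $\mcO$ has positive characteristic, then
$\alpha(\EL_n(\mcO))=\alpha_{\mathrm{fin}}(\EL_n(\mcO))$.
\end{thmABC}

By Suslin's theorem~\cite{Su}, $\EL_n=\SL_n$ for $n\geq3$ over polynomial
rings with coefficients in $\Z$ or in a field. Hence the groups
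$\SL_3(\F_p[t_1,\dots,t_d])$ are finitely generated, Zariski dense in $\SL_3$,
and have polynomial representation growth of arbitrarily large degree.

\subsection{Discussion of results and techniques}
The number $2^d-2$ has a simple origin. The $j$-th congruence subgroup is
abelian modulo the $2j$-th, and doubling $j$ raises the index roughly to the
power $2^d$. An inequality of Lubotzky and Martin converts this into the lower
bound. The substance of Theorem~\ref{thm:A} is that no other family of
characters grows faster.

For the upper bound we filter the group by monomials in lexicographic order
and build a character one layer at a time, starting from the centre. The
values on the layer of exponent $c$ are constrained by the commutators of the
layers of exponents $a$ and $b$, where $a+b=c$. A constraint can be evaded
only at the price of increasing the degree of the character. This resembles
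the algorithms of Berlekamp--Massey and Sakata~\cite{Ma,Sa} for Hankel
matrices, and our distinction between light and heavy steps adapts the
majority voting of Feng and Rao~\cite{FR}. Since there is no commutator matrix
to work with, we extract the necessary ranks from averages of character
values. The pairing that arises is a classical one in Clifford theory;
cf.~\cite[Section~2]{Is}.

To reach the exact exponent we must choose the decompositions $a+b=c$ without
any loss. All coordinates of $c$ except the last are split according to the
binomial distribution. In the first coordinate this gains a factor $2$ over
the obvious estimate, because the ranks are symmetric in $a$ and $b$. In the
last coordinate a sumset inequality for semisimple Lie algebras gains a second
factor $2$. The two gains need two different coordinates, which is where
$d\geq2$ enters.

For this reason the method does not determine $\alpha(\SL_n(\Z_p))$ or
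$\alpha(\SL_n(\Z))$. Nor does it give the exact degree in
Theorem~\ref{thm:C}. Our sharp estimates are not uniform in the residue field,
and the congruence kernel, which is governed by $K_2$, contributes further
representations. Theorem~\ref{thm:C} is therefore proved by a separate and
cruder argument.

\begin{qun}
What is the exact value of $\alpha(\SL_n(\F_p[t_1,\dots,t_d]))$ for $n\geq3$
and $d\geq2$?
\end{qun}

\begin{qun}
Does Theorem~\ref{thm:A} hold for all $p$ if $\Lambda$ has characteristic $0$
and the Lie algebra of $\bfG$ over $\F_q$ is perfect?
\end{qun}

\subsection{Organisation and notation}
\subsubsection{Organisation of the paper}
Part~\ref{part:one} supplies two independent tools:
Section~\ref{sec:central} treats characters of finite $p$-groups, and
Section~\ref{sec:sumsets} proves the sumset inequality. In
Part~\ref{part:two} they are combined. Section~\ref{sec:upper} establishes the
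upper bound, Section~\ref{sec:abscissae} completes the proofs of
Theorem~\ref{thm:A} and Corollary~\ref{cor:B}, and Section~\ref{sec:global}
proves Theorem~\ref{thm:C}.

\subsubsection{Notation}
We write $\N_0=\{0,1,2,\dots\}$ and $[x,y]=xyx^{-1}y^{-1}$. The symbol $\Av$
denotes the average over a finite set. For an irreducible character $\chi$ of
a finite $p$-group we put
\[
 \hchi=\chi/\chi(1)\qquad\text{and}\qquad\delta(\chi)=2\log_p\chi(1).
\]
Elementary abelian $p$-groups $L$ are regarded as $\F_p$-vector spaces, and
$L^\vee=\Hom(L,\C^*)$. The rank of a bicharacter on a product of two such
groups is the rank of the corresponding $\F_p$-bilinear form.

\part{Counting formalism}\label{part:one}

\section{Characters along a central series}\label{sec:central}

Let $P$ be a finite $p$-group and $I$ a finite, non-empty, totally ordered
set. Adjoin a largest element $\infty$ to $I$, and write $a^+$ for the
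successor of $a\in I$. We fix a descending central series $(P_a)$ with
$P_{\min I}=P$ and $P_\infty=1$, whose factors $L_a=P_a/P_{a^+}$ are
elementary abelian.

\subsection{Commutator averages}
Let $\chi\in\Irr(P)$. For $a,b\in I$ and cosets $u\in L_a$, $v\in L_b$, define
\[
 \Psi_{a,b}(u,v)=\Av_{x\in u,\,y\in v}\hchi([x,y]).
\]
Note that $\Psi_{b,a}(v,u)$ is the complex conjugate of $\Psi_{a,b}(u,v)$.

\begin{lem}\label{lem:pairing}
The support of $\Psi_{a,b}$ is a product $X_{a,b}\times X_{b,a}$ of subspaces
$X_{a,b}\leq L_a$ and $X_{b,a}\leq L_b$. On its support, $\Psi_{a,b}$ is a
positive multiple of a bicharacter.
\end{lem}

\begin{proof}
By symmetry we may assume that $a\leq b$. Put $Q=P_{b^+}$. Let $\mcH$ be a
module affording $\chi$, and let $\mcH_\theta=W_\theta\otimes U_\theta$ be its
non-zero $Q$-isotypic components, where $W_\theta$ affords
$\theta\in\Irr(Q)$. An element $x$ of the inertia group $T_\theta\leq P$ acts
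on $\mcH_\theta$ as $x_1\otimes x_2$, with factors unique up to scalars. If
$x\in T_\theta$ and $y\in T_\theta\cap P_b$, then $[x,y]\in Q$, so that
$[x_2,y_2]$ is a scalar $\langle x,y\rangle_\theta$. This scalar is
multiplicative in each argument, and equals $1$ if $x$ or $y$ lies in $Q$.

We claim that, for all $x\in P$ and $y\in P_b$,
\begin{equation}\label{eq:schur}
 \Av_{g,h\in Q}\chi([xg,yh])=\sum_{\theta:\;x,y\in T_\theta}
 \frac{\dim\mcH_\theta}{\theta(1)^2}\,\langle x,y\rangle_\theta.
\end{equation}
In terms of matrix units $e^\theta_{ij}\in\C Q$, the Schur relations say that
$\Av_g\,g\otimes g^{-1}=\sum_\theta\theta(1)^{-1}\sum_{i,j}
e^\theta_{ij}\otimes e^\theta_{ji}$. The left hand side of~\eqref{eq:schur}
is therefore
\[
 \sum_{\theta,\eta}\frac{1}{\theta(1)\eta(1)}\sum_{i,j,k,l}
 \Tr_{\mcH}\big(x\,e^\theta_{ij}\,y\,e^\eta_{kl}\,e^\theta_{ji}\,x^{-1}
 e^\eta_{lk}\,y^{-1}\big).
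\]
A term vanishes unless $\eta=\theta$, $l=j$ and $x,y\in T_\theta$. For such
$\theta$ the trace factors over $W_\theta\otimes U_\theta$. Since
$\sum_ie_{ij}y_1e_{ki}$ is the scalar $(y_1)_{jk}$, the first factor
contributes $\sum_{j,k}(y_1)_{jk}\Tr(e_{jk}y_1^{-1})=\theta(1)$. The second
contributes $\langle x,y\rangle_\theta\dim U_\theta$. This
proves~\eqref{eq:schur}.

Now average over $x\in u$ and $y\in v$. Both sets are unions of cosets of $Q$
and are invariant under conjugation by $P$, which permutes the constituents
$\theta$ transitively. Hence, for any one of them,
\[
 \Psi_{a,b}(u,v)=\frac{1}{\theta(1)^2|u||v|}
 \sum_{x\in u\cap T_\theta,\;y\in v\cap T_\theta}\langle x,y\rangle_\theta.
\]
The lemma follows. Here $X_{a,b}$ is the image of $T_\theta\cap P_a$, and
$X_{b,a}$ is the image of the group of all $y\in T_\theta\cap P_b$ with
$\langle T_\theta\cap P_{a^+},y\rangle_\theta=1$.
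\end{proof}

Let $r(a,b)=r(b,a)$ denote the rank of the bicharacter in
Lemma~\ref{lem:pairing}.

\begin{pro}\label{pro:ranks}
One has $X_{a,b}\subseteq X_{a,b'}$ whenever $b\leq b'$. Moreover,
\[
 \codim X_{a,b}=\sum_{b'>b}r(a,b')\qquad\text{and}\qquad
 \sum_{a,b\in I}r(a,b)=\delta(\chi).
\]
\end{pro}

\begin{proof}
If $b^+\in I$, then $\Psi_{a,b}(u,0)=\Av_v\Psi_{a,b^+}(u,v)$, which gives the
inclusions. For $a,b\in I\cup\{\infty\}$ define $\rho(a,b)$ by
\[
 p^{-\rho(a,b)}=\Av_{x\in P_a,\,y\in P_b}\hchi([x,y]).
\]
Then $\rho(a,b)=0$ if $a$ or $b$ is $\infty$. For $a,b\in I$ we have
$\Psi_{a,b}(0,0)=p^{-\rho(a^+,b^+)}$. Averaging $\Psi_{a,b}$ over
$L_a\times0$, over $0\times L_b$ and over $L_a\times L_b$ yields
\begin{align*}
 \rho(a,b^+)&=\rho(a^+,b^+)+\codim X_{a,b},\\
 \rho(a^+,b)&=\rho(a^+,b^+)+\codim X_{b,a},\\
 \rho(a,b)&=\rho(a^+,b^+)+\codim X_{a,b}+\codim X_{b,a}+r(a,b).
\end{align*}
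Thus $r(a,b)=\rho(a,b)-\rho(a^+,b)-\rho(a,b^+)+\rho(a^+,b^+)$, and so
$\rho(a,b)=\sum_{a'\geq a,\,b'\geq b}r(a',b')$. The first formula follows. So
does the second, because $\Av_{x,y\in P}\hchi([x,y])=\chi(1)^{-2}$.
\end{proof}

\subsection{The tree of restrictions}\label{subsec:tree}
We form a rooted tree whose vertices at level $c\in I\cup\{\infty\}$ are the
functions $\hchi|_{P_c}$, for $\chi\in\Irr(P)$. The parent of a vertex at
level $c\in I$ is its restriction to $P_{c^+}$. The leaves correspond
bijectively to the irreducible characters of $P$.

\begin{lem}\label{lem:tree}
Let $f$ be a vertex at level $c^+$. The group $L_c^\vee$ acts transitively, by
multiplication, on the children of $f$. If $Z(f)$ denotes their common
stabiliser, then for every $\chi\in\Irr(P)$ one has
\[
 \sum_{c\in I}\dim Z\big(\hchi|_{P_{c^+}}\big)=\delta(\chi).
\]
\end{lem}

\begin{proof}
By Clifford's theorem, the vertices at level $c$ are the averages of
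$\phi/\phi(1)$ over the $P$-orbits in $\Irr(P_c)$. In particular they are
pairwise orthogonal. The elements of $L_c^\vee$ are $P$-invariant, so they
permute the children of $f$. Any two children arise from characters
$\phi,\phi'$ whose restrictions to $P_{c^+}$ share a constituent. Inducing
$\phi|_{P_{c^+}}$ to $P_c$ gives $\sum_{\mu\in L_c^\vee}\mu\phi$, whence
$\phi'=\mu\phi$ for some $\mu$.

Put $S_c=\sum_{x\in P_c}|\hchi(x)|^2$, and evaluate
$\sum_{\mu\in L_c^\vee}\sum_{x\in P_c}\mu(x)|\hchi(x)|^2$ in both orders. This
gives $|L_c|\,S_{c^+}=|Z(\hchi|_{P_{c^+}})|\,S_c$. Multiply over $c\in I$, and
use $S_\infty=1$ and $S_{\min I}=|P|/\chi(1)^2$.
\end{proof}

\section{Sumsets in semisimple Lie algebras}\label{sec:sumsets}

Throughout this section $h$ and $M$ are integers with $0\leq h<M$. For a
cofinite set $S\subseteq\N_0$ we write $\gamma(S)=|\N_0\setminus S|$. The
first lemma extends the usual proof that $|S+T|\geq|S|+|T|-1$ for finite sets
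of integers.

\begin{lem}\label{lem:sumset}
Let $S,T\subseteq\N_0$ be cofinite. The number of $j\in\N_0$ with at most $h$
representations $j=s+t$, where $(s,t)\in S\times T$, is at most
\[
 (1-h/M)^{-1}\big(\gamma(S)+\gamma(T)+M-1\big).
\]
\end{lem}

\begin{proof}
Write $S=\{s_0<s_1<\cdots\}$ and $T=\{t_0<t_1<\cdots\}$. For $0\leq m<M$, the
sequence $s_{2m+\lceil i/2\rceil}+t_{\lfloor i/2\rfloor}$, $i\in\N_0$, is
strictly increasing, and its $i$-th term is $i+2m+\gamma(S)+\gamma(T)$ for
large $i$. It therefore omits exactly $2m+\gamma(S)+\gamma(T)$ elements of
$\N_0$. No pair $(s,t)$ is used by two of these $M$ sequences. Hence a number
with at most $h$ representations is omitted by at least $M-h$ of them. Now sum
over $m$.
\end{proof}

Let $L$ be the Lie algebra of a semisimple group over $\F_q$ for which $p$ is
very good. We regard $L$ as a Lie algebra over $\F_p$, of dimension $\ell$.

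\begin{pro}\label{pro:lie}
Let $(A_i)_{i\in\N_0}$ and $(B_i)_{i\in\N_0}$ be sequences of
$\F_p$-subspaces of $L$, almost all equal to $L$. For $j\in\N_0$ let
$\mcE_j\subseteq\N_0$ have at most $h$ elements, and put
\[
 W_j=\sum_{0\leq i\leq j,\;i\notin\mcE_j}[A_i,B_{j-i}].
\]
Then
\[
 \Big(1-\frac hM\Big)\sum_j\codim W_j\leq
 \sum_i\codim A_i+\sum_i\codim B_i+\ell(M-1).
\]
\end{pro}

\begin{proof}
\emph{Step 1: reduction to graded subspaces.}
Extend scalars from $\F_p$ to $\overline{\F}_p$. Then $L$ becomes the Lie
algebra $\mfh\oplus\bigoplus_{\phi\in\Phi}\mfg_\phi$ of a semisimple group for
which $p$ is still very good. Grade it by a cocharacter taking distinct
non-zero values on $\Phi$. Replace each $A_i$ and $B_i$ by the span of the
lowest homogeneous components of its elements. This preserves their
dimensions. It does not increase $\dim W_j$, since a non-zero bracket of
lowest components is the lowest component of the bracket. We may thus assume
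that each $A_i$, $B_i$ and $W_j$ is a sum of root spaces and of a subspace of
$\mfh$.

\emph{Step 2: weights.}
Consider the complex semisimple Lie algebra with root system $\Phi$. Let
$(\,,\,)$ be its Killing form and put $u_\phi=(\phi,\phi)$. On the real span
of the roots one has $\sum_\phi(\phi,x)^2=(x,x)$. Summing over an orthonormal
basis of the span of a subset $\Theta\subseteq\Phi$ gives
\begin{equation}\label{eq:cartan}
 \sum_{\phi\in\Theta}u_\phi\leq\rk\Theta,\qquad
 \text{with equality for }\Theta=\Phi.
\end{equation}
Choose root vectors with $(e_\phi,e_{-\phi})=1$ whose structure constants are
real and satisfy $N_{-\phi,-\psi}=-N_{\phi,\psi}$. Then
$N_{\phi,\psi}=N_{\psi,\eta}=N_{\eta,\phi}$ whenever $\phi+\psi+\eta=0$;
see~\cite[Section~VI.1]{Kn}. Put $\nu(\phi,\psi)=N_{\phi,\psi}^2$ if $\phi$,
$\psi$ and $\phi+\psi$ are roots, and $\nu(\phi,\psi)=0$ otherwise. Expanding
$\Tr(\ad e_\phi\,\ad e_{-\phi})=1$ over the root space decomposition, we find
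\begin{equation}\label{eq:casimir}
 2u_\phi+\sum_\psi\nu(\psi,\phi-\psi)=2u_\phi+\sum_\psi\nu(\phi,\psi)=1.
\end{equation}

We use two consequences of $p$ being very good. First, the Chevalley structure
constants are non-zero modulo $p$, so that
$[\mfg_\phi,\mfg_\psi]=\mfg_{\phi+\psi}$ whenever $\nu(\phi,\psi)\neq0$.
Secondly, for every $\Theta\subseteq\Phi$, the quotient of the character
lattice by $\Z\Theta$ and that of the cocharacter lattice by $\Z\Theta^\vee$
have no $p$-torsion; see~\cite[Section~2]{He}. Hence the roots in $\Theta$
span a subspace of dimension $\rk\Theta$ in $\mfh^*$, and the lines
$[\mfg_\phi,\mfg_{-\phi}]$, $\phi\in\Theta$, span a subspace of the same
dimension in $\mfh$.

\emph{Step 3: averaging.}
Define the cofinite sets
\[
 S_\phi=\{i\mid\mfg_\phi\subseteq A_i\},\qquad
 S'_\phi=\{i\mid\phi(A_i\cap\mfh)\neq0\},
\]
and define $T_\phi,T'_\phi$ in the same way from the $B_i$. For
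$S,T\subseteq\N_0$ put $\epsilon_j(S,T)=0$ if $j\in(S\setminus\mcE_j)+T$, and
$\epsilon_j(S,T)=1$ otherwise. We claim that
\begin{multline}\label{eq:average}
 \codim W_j\leq\sum_{\phi,\psi}\nu(\phi,\psi)\,\epsilon_j(S_\phi,T_\psi)\\
 +\sum_\phi u_\phi\big(\epsilon_j(S'_\phi,T_\phi)+\epsilon_j(S_\phi,T'_\phi)
 +\epsilon_j(S_\phi,T_{-\phi})\big).
\end{multline}
Indeed, suppose that $\mfg_\phi\not\subseteq W_j$. Then $\epsilon_j$ equals
$1$ on $(S'_\phi,T_\phi)$, on $(S_\phi,T'_\phi)$, and on
$(S_\psi,T_{\phi-\psi})$ whenever $\psi,\phi-\psi\in\Phi$.
By~\eqref{eq:casimir} these terms add up to $1$. Next let $\Theta$ be the set
of roots $\phi$ with $\epsilon_j(S_\phi,T_{-\phi})=0$. By~\eqref{eq:cartan},
the codimension of $W_j\cap\mfh$ in $\mfh$ is at most
$\rk\Phi-\rk\Theta\leq\sum_{\phi\notin\Theta}u_\phi$. This
proves~\eqref{eq:average}.

Sum~\eqref{eq:average} over $j$ and apply Lemma~\ref{lem:sumset} to each pair
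of sets. The coefficients in~\eqref{eq:average} add up to
$|\Phi|+\rk\Phi=\ell$, which accounts for the term $\ell(M-1)$.
By~\eqref{eq:casimir}, the sets $S_\phi$ and $S'_\phi$ contribute
\[
 \sum_\phi\gamma(S_\phi)+\sum_\phi u_\phi\gamma(S'_\phi)
 =\sum_i\Big(\big|\{\phi\mid\mfg_\phi\not\subseteq A_i\}\big|
 +\sum_{\phi(A_i\cap\mfh)=0}u_\phi\Big).
\]
By~\eqref{eq:cartan}, the innermost sum is at most the codimension of
$A_i\cap\mfh$ in $\mfh$. The total is thus at most $\sum_i\codim A_i$. The
sets $T_\phi$ and $T'_\phi$ are treated in the same way.
\end{proof}

Taking $A_i=B_i=L$, $h=0$ and $M=1$ recovers the fact that $L$ is perfect.

\part{Applications}\label{part:two}

\section{Counting characters of congruence subgroups}\label{sec:upper}

Let $\bfG$ be a semisimple group scheme over a complete Noetherian local ring
$\Lambda$ with residue field $\F_q$, and suppose that $p$ is very good for
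$\bfG$. Write $G^j$ for the kernel of $\bfG(\Lambda)\to\bfG(\Lambda/\mfm^j)$.
Let $L$ be the Lie algebra of $\bfG$ over $\F_q$, and $\ell=\dim_{\F_p}L$. In
this section we prove the following.

\begin{thm}\label{thm:upper}
If $\mfm=(t_1,\dots,t_e)$ with $e\geq2$, then
\[
 \log R_N(G^1)\leq(2^e-2)\log N+O\big((\log N)^{1-1/(5e)}\big).
\]
\end{thm}

\subsection{Filtrations}\label{subsec:filtrations}
As $\bfG$ is smooth, co-ordinates at the identity identify $G^1$ with the set
of $(\dim\bfG)$-tuples over $\mfm$, with multiplication given by a formal
group law over $\Lambda$. The commutator is given by power series in two sets
of variables. Each of their monomials involves variables from both sets, and
their quadratic part is the Lie bracket; cf.~\cite[Chapter~13]{DDMS}.

\begin{lem}\label{lem:level}
Every $\chi\in\Irr(G^1)$ factors through $G^1/G^{\delta(\chi)+2}$.
\end{lem}

\begin{proof}
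Suppose that $\ker\chi$ contains $G^{k+1}$ but not $G^k$. Then $\hchi$
restricts to a non-trivial linear character $\mu$ of the central factor
$G^k/G^{k+1}\cong L\otimes_{\F_q}\mfm^k/\mfm^{k+1}$. Apply
Section~\ref{sec:central} to the series $G^i/G^{k+1}$, $1\leq i\leq k$. For
$0<i<k$ we have $\Psi_{i,k-i}(u,v)=\mu([u,v])$. This bicharacter is
non-trivial because $L$ is perfect. Thus $r(i,k-i)\geq1$, and
Proposition~\ref{pro:ranks} gives $k-1\leq\delta(\chi)$.
\end{proof}

Fix a large integer $D$. The characters with $\delta(\chi)\leq D$ are then
characters of $P=G^1/G^{D+2}$. Order $\N_0^e$ lexicographically, the first
co-ordinate being the most significant. For $c\in\N_0^e$ consider the ideals
\begin{equation}\label{eq:ideals}
 J_c=(t^a\mid a\geq c)\qquad\text{and}\qquad J_{>c}=(t^a\mid a>c)
\end{equation}
of $\Lambda/\mfm^{D+2}$, where $t^a=t_1^{a_1}\cdots t_e^{a_e}$. Since
$\mfm J_c\subseteq J_{>c}$, the quotient $J_c/J_{>c}$ is spanned by $t^c$ over
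$\F_q$. Let $I$ be the set of all $c\neq0$ with $t^c\notin J_{>c}$. Then
$|I|<(D+2)^e$. If $t^a\in J_{>a}$, then $t^{a+b}\in J_{>a+b}$ for all $b$.
Hence $a+b\in I$ implies $a,b\in I\cup\{0\}$.

For $c\in I$ let $P_c\leq P$ be the congruence subgroup of level $J_c$. These
groups form a central series as in Section~\ref{sec:central}, and
multiplication by $t^c$ identifies $L$ with $L_c$. If $a,b$ and $c=a+b$ lie in
$I$, then $[P_a,P_b]\subseteq P_c$, and the induced map
$L_a\times L_b\to L_c$ is the Lie bracket of $L$.

\subsection{Light and heavy vertices}
Consider a vertex $f'=\hchi|_{P_c}$, with $c\in I$, of the tree from
Section~\ref{subsec:tree}. For $a,b\in I$ with $a+b=c$, the function
$\Psi_{a,b}$ depends only on $f'$. Replacing $f'$ by $\mu f'$, where
$\mu\in L^\vee$, has the effect
\begin{equation}\label{eq:twist}
 \Psi_{a,b}(u,v)\longmapsto\mu([u,v])\,\Psi_{a,b}(u,v).
\end{equation}
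In particular, the spaces $X_{a,b}$ with $a+b=c$ depend only on the parent of
$f'$.

Fix an integer $z\geq1$, and put $h=(\ell+1)z$. We call $f'$ \emph{light} if
$\sum_{a+b=c}r(a,b)\leq z$, and \emph{heavy} otherwise. By
Proposition~\ref{pro:ranks}, the path from the root to a leaf $\hchi$ contains
at most $\delta(\chi)/z$ heavy vertices.

\begin{lem}\label{lem:light}
For each vertex $f$ at level $c^+$ there are a subspace $V(f)$, with
$Z(f)\leq V(f)\leq L^\vee$, and a set $\mcE(f)\subseteq I$ of size at most $h$
such that
\begin{enumerate}
\item $f$ has at most $|V(f):Z(f)|$ light children;
\item $V(f)$ annihilates $[X_{a,b},X_{b,a}]$ whenever $a,b\in I$, $a+b=c$ and
$a\notin\mcE(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $f$ has no light child, take $V(f)=Z(f)$ and $\mcE(f)=\varnothing$, and
use~\eqref{eq:twist}. Otherwise fix a light child $f'$, and let $V(f)$ be
spanned by all $\mu$ such that $\mu f'$ is light. Then~(1) holds by
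Lemma~\ref{lem:tree}. Among these $\mu$ choose a basis $\mu_1,\dots,\mu_k$ of
$V(f)$; here $k\leq\ell$. Let $\mcE(f)$ consist of all $a$ such that
$r(a,c-a)\neq0$ for one of $f',\mu_1f',\dots,\mu_kf'$. Then $|\mcE(f)|\leq h$.
For $a\notin\mcE(f)$, all $k+1$ bicharacters on $X_{a,b}\times X_{b,a}$ are
trivial, and~\eqref{eq:twist} gives~(2).
\end{proof}

The next proposition is the central estimate of the paper.

\begin{pro}\label{pro:main}
Let $M>h$ be an integer. For every $\chi\in\Irr(P)$,
\[
 \Big(1-\frac hM\Big)\sum_{c\in I}\dim V\big(\hchi|_{P_{c^+}}\big)
 \leq2^{e-1}\delta(\chi)+2^e\ell+\ell M^{2e-1}.
\]
\end{pro}

\begin{proof}
Write $V_c$ and $\mcE_c$ for the objects attached to $\hchi|_{P_{c^+}}$ by
Lemma~\ref{lem:light}. Put $V_c=0$ and $\mcE_c=\varnothing$ if $c\notin I$. We
write elements of $\N_0^e$ as pairs in $\N_0^{e-1}\times\N_0$. Since $e\geq2$,
the most significant co-ordinate belongs to the first member of the pair.

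For $\sigma,\tau\in\N_0^{e-1}$ and $i\in\N_0$ define a subspace
$A^{\sigma,\tau}_i\leq L$ as follows. If $a=(\sigma,i)$ lies in $I$, let
\[
 A^{\sigma,\tau}_i=\bigcap_{b\in I,\;b_1\geq\tau_1}X_{a,b},
\]
an empty intersection being $L$. Put $A^{\sigma,\tau}_i=0$ if $a=0$, and
$A^{\sigma,\tau}_i=L$ in all other cases. By Proposition~\ref{pro:ranks} the
spaces in the intersection are nested, and
\begin{equation}\label{eq:gaps}
 g(\sigma,\tau):=\sum_i\codim A^{\sigma,\tau}_i
 \leq\ell\cdot\mathbf{1}_{\sigma=0}
 +\sum_{a=(\sigma,i)\in I}\;\sum_{b\in I,\;b_1\geq\tau_1}r(a,b).
\end{equation}
By Lemma~\ref{lem:light}, for $c=(\sigma+\tau,j)$ and $0\leq i\leq j$,
\begin{equation}\label{eq:kills}
 V_c\text{ annihilates }[A^{\sigma,\tau}_i,A^{\tau,\sigma}_{j-i}]
 \quad\text{unless }(\sigma,i)\in\mcE_c.
\end{equation}

We introduce the binomial weights
\[
 w(\sigma,\tau)=w(\tau,\sigma)=\prod_{k=1}^{e-1}
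 \binom{\sigma_k+\tau_k}{\sigma_k}2^{-\sigma_k-\tau_k}.
\]
For each $\kappa\in\N_0^{e-1}$ they satisfy
$\sum_{\sigma+\tau=\kappa}w(\sigma,\tau)=1$. Call $\kappa$ \emph{small} if all
its co-ordinates are less than $M^2$. We claim that
\begin{equation}\label{eq:line}
 \Big(1-\frac hM\Big)\sum_j\dim V_{(\kappa,j)}
 \leq2\sum_{\sigma+\tau=\kappa}w(\sigma,\tau)g(\sigma,\tau)
 +\ell M\cdot\mathbf{1}_{\kappa\text{ small}}.
\end{equation}

Suppose first that $\kappa$ is small. For $\sigma+\tau=\kappa$, apply
Proposition~\ref{pro:lie} to the sequences $A^{\sigma,\tau}$ and
$A^{\tau,\sigma}$ and the sets $\{i\mid(\sigma,i)\in\mcE_{(\kappa,j)}\}$.
By~\eqref{eq:kills}, the left hand side of~\eqref{eq:line} is at most
$g(\sigma,\tau)+g(\tau,\sigma)+\ell M$. Averaging with the weights $w$ gives
the claim.

Suppose next that $\kappa$ is not small. Since $\binom mi2^{-m}\leq m^{-1/2}$
for $m\geq1$, each weight with $\sigma+\tau=\kappa$ is at most $1/M$. For fixed
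$j$, the $\sigma$ which occur as first members of elements of
$\mcE_{(\kappa,j)}$ thus have total weight at most $h/M$. For all other
$\sigma$, statement~\eqref{eq:kills} holds without exception. Hence
\[
 \Big(1-\frac hM\Big)\dim V_{(\kappa,j)}\leq
 \sum_{\sigma+\tau=\kappa}w(\sigma,\tau)
 \codim\sum_{i=0}^j[A^{\sigma,\tau}_i,A^{\tau,\sigma}_{j-i}].
\]
Sum over $j$, and apply Proposition~\ref{pro:lie} with $(0,1)$ in place of
$(h,M)$. This completes the proof of~\eqref{eq:line}.

It remains to sum~\eqref{eq:line} over $\kappa$. There are $M^{2e-2}$ small
$\kappa$. For $m,m'\in\N_0$ put
\[
 F(m,m')=\sum_{k=0}^{m'}\binom{m+k}{m}2^{-m-k}.
\]
Then $F(m,m')/2$ is the probability that a fair coin shows its $(m+1)$-th head
before its $(m'+1)$-th tail. Consequently
\[
 \lim_{m'\to\infty}F(m,m')=2\qquad\text{and}\qquad F(m,m')+F(m',m)=2.
\]
Using~\eqref{eq:gaps}, and then the symmetry $r(a,b)=r(b,a)$, we obtain
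\begin{align*}
 2\sum_{\sigma,\tau}w(\sigma,\tau)g(\sigma,\tau)
 &\leq2^e\ell+2^{e-1}\sum_{a,b\in I}r(a,b)F(a_1,b_1)\\
 &=2^e\ell+2^{e-1}\sum_{a,b\in I}r(a,b)
 =2^e\ell+2^{e-1}\delta(\chi).\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Put $\eta=1/(4e)$, $z=\lceil D^\eta\rceil$ and $M=\lceil D^{2\eta}\rceil$.
Then $h/M=O(D^{-\eta})$ and $M^{2e-1}=O(D^{1-\eta})$. By
Proposition~\ref{pro:main} and Lemma~\ref{lem:tree}, every $\chi$ with
$\delta(\chi)\leq D$ satisfies
\begin{equation}\label{eq:product}
 \log_p\prod_f|V(f):Z(f)|\leq(2^{e-1}-1)D+O(D^{1-\eta}),
\end{equation}
where $f$ runs over the proper ancestors of the leaf $\hchi$. The implied
constant depends only on $e$ and $\ell$.

Fix $\Omega\subseteq I$ with $|\Omega|\leq D/z$. Consider the subtree formed by
the paths to those leaves $\hchi$ which have $\delta(\chi)\leq D$ and whose
heavy vertices occur exactly at the levels in $\Omega$. In this subtree, a
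vertex $f$ at level $c^+$ has at most $|V(f):Z(f)|$ children if
$c\notin\Omega$, and at most $p^\ell$ children if $c\in\Omega$.

In any finite rooted tree, the number of leaves is at most the largest product
of the numbers of children along a path from the root to a leaf. Indeed, the
reciprocals of these products add up to $1$. So our subtree has at most
$p^{\ell D/z}$ times as many leaves as the largest product
in~\eqref{eq:product}.

There are at most $(|I|+1)^{D/z}\leq(D+2)^{eD/z}$ choices for $\Omega$.
Therefore
\[
 \log_p\big|\{\chi\in\Irr(G^1)\mid\delta(\chi)\leq D\}\big|
 \leq(2^{e-1}-1)D+O(D^{1-\eta}\log D).
\]
Taking $D=\lceil2\log_pN\rceil$ proves the theorem. \qed

\section{Abscissae of convergence and finite quotients}\label{sec:abscissae}

\subsection{Lower bounds}
Let $K\trianglelefteq H$ be open subgroups of a profinite group $G$, with
$H/K$ abelian. Each linear character of $H/K$ lies under an irreducible
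character of $G$ of degree at most $|G:H|$, and each of the latter lies over
at most $|G:H|$ of the former. As in~\cite[Lemma~2.6]{LM}, it follows that
\begin{equation}\label{eq:LM}
 R_{|G:H|}(G)\geq|G:K|/|G:H|^2.
\end{equation}

\begin{pro}\label{pro:lower}
Let $\bfG$ be a non-trivial semisimple group scheme over a complete Noetherian
local ring $\Lambda$ of dimension $d\geq1$ with finite residue field. Then
\[
 \log R_N(G^1)\geq(2^d-2)\log N-O\big((\log N)^{1-1/d}\big).
\]
\end{pro}

\begin{proof}
Put $N_j=|G^1:G^j|$. The length of $\Lambda/\mfm^j$ is eventually a polynomial
of degree $d$ in $j$, so $\log N_j=Cj^d+O(j^{d-1})$ with $C>0$. Since
$G^j/G^{2j}$ is abelian, \eqref{eq:LM} gives $R_N(G^1)\geq N_{2j}/N_j^2$ for
$N_j\leq N<N_{j+1}$.
\end{proof}

\begin{exm}\label{exm:bad}
Let $\Lambda=\F_q[\![t_1,\dots,t_d]\!]$ and $\bfG=\SL_n$, where $p\mid n$. Let
$H$ consist of the elements of $G^1$ which are scalar modulo $\mfm^j$. Then
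$H/G^{2j}$ is abelian. Every scalar in $1+\mfm^{\lceil j/p\rceil}$ has
determinant $1$ modulo $\mfm^j$. Hence
$\log_q|G^1:H|\leq(n^2-2+p^{-d}+o(1))\,j^d/d!$, and~\eqref{eq:LM} yields
\[
 \alpha(G^1)\geq2^d\,\frac{n^2-1}{n^2-2+p^{-d}}-2>2^d-2.
\]
\end{exm}

\subsection{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}}
If $H$ is an open subgroup of index $m$ in $G$, then Frobenius reciprocity
gives
\begin{equation}\label{eq:index}
 R_N(G)\leq mR_N(H)\qquad\text{and}\qquad R_N(H)\leq mR_{mN}(G).
\end{equation}
It thus suffices to prove Theorem~\ref{thm:A} for $G^1$. As $\Lambda$ is
regular, $\mfm$ is generated by $d$ elements. The assertion now follows from
Theorem~\ref{thm:upper} and Proposition~\ref{pro:lower}. \qed

\smallskip
For Corollary~\ref{cor:B}, note that a finite quotient $H$ of $\bfG(\Lambda)$
has at most $|H|/N^2$ irreducible characters of degree greater than $N$. Hence
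$\mathrm{k}(H)\leq R_N(\bfG(\Lambda))+|H|/N^2$, and the choice
$N=|H|^{2^{-d}}$ gives the upper bound in~(1). The group
$H=\bfG(\Lambda/\mfm^j)$ has the abelian subgroup $G^{\lceil j/2\rceil}/G^j$,
of index $|H|^{2^{-d}+o(1)}$. The matching lower bound follows
from~\eqref{eq:LM}.

By the formula of Frobenius and Mednykh, the ratio in~(2) equals
$\zeta_H(2g-2)$. Its supremum over $H$ is $\zeta_{\bfG(\Lambda)}(2g-2)$, so~(2)
follows from Theorem~\ref{thm:A}. \qed

\section{Groups over finitely generated rings}\label{sec:global}

In this section we prove Theorem~\ref{thm:C}. Fix $n\geq3$. The Steinberg
group $\St_n(\mcO)$ has generators $x_{ij}(a)$, for $i\neq j$ and $a\in\mcO$.
They are additive in $a$ and satisfy $[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)$ for
$i\neq k$, and $[x_{ij}(a),x_{kl}(b)]=1$ for $j\neq k$, $i\neq l$. This group
maps onto $\EL_n(\mcO)$.

\subsection{Finite local rings}
Let $A$ be a finite local ring with residue field $\F_q$ and maximal ideal
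$\mfm=(t_1,\dots,t_e)$. We need the following facts; see~\cite{DS,vdK}
and~\cite[Sections~III.5 and~III.6]{We}. The group $\St_n(A)$ is a central
extension of $\SL_n(A)$ by $K_2(A)$, and $K_2(\F_q)=1$. For an ideal
$S\subseteq\mfm$ the map $K_2(A)\to K_2(A/S)$ is onto. Its kernel $K(S)$ is
generated by the Dennis--Stein symbols $\langle y,a\rangle$ with $y\in S$ and
$a\in A$. These symbols satisfy
\[
 \langle a,b\rangle=\langle b,a\rangle^{-1},\quad
 \langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\quad
 \langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle.
\]
Put $m=n^2-1+e$.

\begin{lem}\label{lem:K2}
Let $S\subseteq\mfm$ be an ideal with $\mfm S=0$. Then $K(S)$ is generated by
the images of the $e$ homomorphisms $S\to K_2(A)$,
$y\mapsto\langle y,t_i\rangle$. Consequently, $|\St_n(A)|\leq|A|^m$.
\end{lem}

\begin{proof}
By the relations, $\langle y,a\rangle$ is additive in $y\in S$, and so has
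order dividing $p$. Also
$\langle y,a+b\rangle=\langle y,a\rangle\langle y,b\rangle$ for $b\in\mfm$.
Every element of $A$ has the form $a^p+\sum_ia_it_i$. Now
$\langle y,a^p\rangle=\langle ya^{p-1},a\rangle^p=1$ and
$\langle y,a_it_i\rangle=\langle ya_i,t_i\rangle$, which proves the first
assertion. By induction $|K_2(A)|\leq|A|^e$, while
$|\SL_n(A)|\leq|A|^{n^2-1}$.
\end{proof}

The \emph{conductor} of a character of the additive group of a ring is the
largest ideal contained in its kernel.

\begin{lem}\label{lem:socle}
Let $\rho$ be an irreducible representation of $\St_n(A)$ of dimension at most
$N$ which is faithful on each subgroup $x_{ij}(A)$. Then there are $m$
additive characters of $A$ whose conductors have index at most $N$ and
intersect in $0$.
\end{lem}

\begin{proof}
We first show that $\dim_{\F_q}\Soc(A)\leq m$. We may assume that $A$ is not a
field. The kernel of an additive character of an $\F_q$-vector space contains
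an $\F_q$-subspace of codimension at most $1$. As $K_2(A)$ acts by scalars,
Lemma~\ref{lem:K2} provides a subspace $S_1\leq\Soc(A)$ of codimension at most
$e$ such that $K(S_1)$ acts trivially.

The kernel of $\St_n(A)/K(S_1)\to\St_n(A/S_1)$ maps isomorphically onto the
abelian congruence subgroup $\spl_n(\F_q)\otimes S_1$ of $\SL_n(A)$. Choose a
linear constituent of $\rho$ on this group. It is trivial on
$\spl_n(\F_q)\otimes S_0$ for some $S_0\leq S_1$ of codimension at most
$n^2-1$. The latter subgroup is normal and has a non-zero fixed vector, so it
acts trivially. It contains $x_{12}(S_0)$, whence $S_0=0$, as required.

Now let $\lambda$ be a character of $A\cong x_{13}(A)$ occurring in $\rho$,
with conductor $J$. On the $\lambda$-eigenspace, $x_{12}(a)$ permutes the
eigencharacters of $x_{23}(A)$, multiplying them by
$b\mapsto\lambda(\pm ab)$. Hence $|A:J|\leq N$. By faithfulness, the conductors
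of all such $\lambda$ intersect in $0$. Some $m$ of them, with repetitions
allowed, already have an intersection which meets $\Soc(A)$ trivially. This
intersection is $0$.
\end{proof}

\begin{lem}\label{lem:hankel}
Let $\Lambda$ be a Noetherian local ring with residue field $\F_q$, whose
maximal ideal is generated by $e$ elements. For $N\geq2$, at most
$N^{2^e+e+1}$ additive characters of $\Lambda$ have a conductor of index at
most $N$.
\end{lem}

\begin{proof}
An ideal $J$ of index $q^l$ contains $\mfm^l$. We work in $\Lambda/\mfm^l$,
with ideals $J_c$ and $J_{>c}$ defined as in~\eqref{eq:ideals}. The set
$\Sigma(J)=\{c\in\N_0^e\mid t^c\in J+J_{>c}\}$ is stable under adding elements
of $\N_0^e$, and its complement has $l$ elements. There are at most $2^{el}$
such sets. Indeed, the complement is determined by recording, for each of its
elements in lexicographic order, which of the $e$ upper neighbours also belong
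to it.

Let $\lambda$ and $\lambda'$ have conductors $J$ and $J'$ with
$\Sigma(J)=\Sigma(J')=\Sigma$. Both characters are trivial on $JJ'$. If
$c\in\Sigma+\Sigma$, then $J_c\subseteq JJ'+J_{>c}$, so that $\lambda$ and
$\lambda'$ agree on $J_c$ as soon as they agree on $J_{>c}$. If
$c\notin\Sigma+\Sigma$, then $\lfloor c/2\rfloor\notin\Sigma$, and this happens
for at most $2^el$ values of $c$. Hence at most $q^{2^el}$ characters belong
to a given $\Sigma$. Now sum $2^{el}q^{2^el}$ over all $l$ with $q^l\leq N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
Let $\rho$ be a finite dimensional complex representation of $\St_n(\mcO)$. By
the commutator relations, the set $J=\{a\mid\rho(x_{ij}(a))=1\}$ is an ideal
independent of $i$ and $j$, and $\rho$ factors through $\St_n(\mcO/J)$. If
$\rho$ has finite image, then $\mcO/J$ is finite. Conversely, a finite ring is
a product of local rings, and $\St_n$ respects finite products for $n\geq3$.
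So, by Lemma~\ref{lem:K2}, $\rho$ has finite image if $\mcO/J$ is finite.

If $\mcO$ has positive characteristic, then $\rho(x_{12}(\mcO))$ is an abelian
complex linear group of finite exponent, and hence finite. Thus $\rho$ has
finite image. This proves the last assertion of the theorem.

For the upper bound we may replace $\EL_n(\mcO)$ by $\St_n(\mcO)$ and assume
that $\mcO=\Z[t_1,\dots,t_{e-1}]$. By the above, the Dirichlet series counting
irreducible representations of finite image is a product
$\prod_\mfm\zeta_\mfm(s)$ over the maximal ideals of $\mcO$. Here
$\zeta_\mfm(s)$ counts the irreducible representations which factor through
some $\St_n(\mcO/\mfm^j)$. Each local ring $\mcO_\mfm$ is regular of dimension
$e$.

Consider a non-trivial representation of dimension at most $N$ counted by
$\zeta_\mfm(s)$, and let $q=|\mcO:\mfm|$. By Lemma~\ref{lem:socle}, its ideal
$J$ is the intersection of $m$ conductors of index at most $N$; in particular
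$N\geq q$. By Lemma~\ref{lem:hankel} there are at most $N^{m(2^e+e+1)}$
possibilities for $J$. By Lemma~\ref{lem:K2}, each group $\St_n(\mcO/J)$ has
order at most $N^{m^2}$. So there are at most $N^B$ such representations,
where
\[
 B=m(2^e+e+1+m)=(n^2+e-1)(2^e+n^2+2e).
\]
For real $s\geq B+2$ it follows that
$\zeta_\mfm(s)-1\leq\sum_{N\geq q}N^{B-s}\leq2q^{B+1-s}$. At most $q^{e-1}$
maximal ideals of $\mcO$ have index $q$. The product therefore converges for
$s>B+e+1$, and $B+e+1\leq(n^2+e)(2^e+n^2+2e)$.

For the lower bound, return to the given ring $\mcO$ and let $\Lambda$ be its
completion at a maximal ideal of height $d$. The residue field is finite, and
$\EL_n(\mcO)$ has dense image in $\SL_n(\Lambda)$. Hence
$\alpha_{\mathrm{fin}}(\EL_n(\mcO))\geq\alpha(\SL_n(\Lambda))\geq2^d-2$, by
Proposition~\ref{pro:lower} and~\eqref{eq:index}. \qed

\end{document}
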